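\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[lined,algoruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pred}{\mathit{pred}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\home}{\mathit{home}}
\newcommand{\cF}{\mathcal{F}}

\title{\bf Incremental $k$-Edge-Connectivity in Directed Graphs\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for every fixed $k$, maintains the $k$-edge-connected blocks of a directed graph with $n$ vertices under $m\ge n$ edge insertions in $m^{1+o(1)}$ total time. At any moment it can:
\begin{itemize}
\item Decide in constant time whether two given vertices are $k$-edge-connected. For $k=2$, a negative answer comes with an edge that separates them, also in constant time.
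\item List all the blocks in $O(n)$ time.
\end{itemize}
The best previous bounds for $k=2$ were $O(mn)$ with separating edges and $O(n^2\log n)$ without them. For $k\ge4$, no almost-linear algorithm was known even for static graphs. Our algorithm is a combinatorial reduction to incremental strongly connected components with polylogarithmic overhead. On a static graph it runs in near-linear time.
\end{abstract}

\section{Introduction}

A dynamic graph algorithm keeps the solution of a problem up to date while the graph is being modified. The algorithm is \emph{incremental} if all modifications are insertions, and it is then judged by the total time it spends on the whole sequence. This paper concerns the incremental maintenance of edge connectivity between pairs of vertices of a directed graph (digraph).

Let $G=(V,E)$ be a digraph. Two vertices $u$ and $v$ are \emph{$k$-edge-connected} if $G$ has $k$ edge-disjoint paths from $u$ to $v$, and also $k$ edge-disjoint paths from $v$ to $u$. This is an equivalence relation. Following \cite{GIP16}, we call its classes the \emph{$k$-edge-connected blocks} of $G$; several later papers call them components. The paths are allowed to leave the block, so a block need not induce a $k$-edge-connected subgraph. For $k=1$, the blocks are the \emph{strongly connected components} (SCCs). If $u$ and $v$ are strongly connected but not $2$-edge-connected, then some edge lies on every path from $u$ to $v$, or on every path from $v$ to $u$. Such an edge is a \emph{witness} for the pair.

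Georgiadis, Italiano, and Parotsidis \cite{GIP16} showed how to maintain the $2$-edge-connected blocks under $m$ insertions in $O(mn)$ total time, with constant-time tests and witnesses. Georgiadis, Giannis, and Italiano \cite{GGI25} obtained $O(n^2\log n)$ total time for the blocks alone. Both bounds are at least quadratic on sparse graphs, and we know of no earlier incremental result on the blocks for $k\ge 3$.

\paragraph{Our Results.}
We maintain the $k$-edge-connected blocks deterministically in $m^{1+o(1)}$ total time for every fixed $k$, and more generally for $k=o(\sqrt{\log n})$ (Theorem~\ref{thm:main}). After every insertion, the data structure can:
\begin{itemize}
\item Decide in $O(1)$ time whether two vertices are $k$-edge-connected, and for $k=2$ return a witness in $O(1)$ time if they are not (Theorem~\ref{thm:witness}).
\item List all the blocks in $O(n)$ time.
\end{itemize}
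The total time is optimal up to a factor $m^{o(1)}$. For $k=2$ it improves polynomially on \cite{GGI25} whenever $m\le n^{2-\epsilon}$. On the densest graphs, their bound can still be smaller by a subpolynomial factor.

For fixed $k$, our only loss beyond polylogarithmic factors comes from the incremental SCC algorithm of Chen et al.~\cite{CKLMP24}, which we use as a black box. This dependence is necessary: if each edge is replaced by $k$ parallel copies, then the blocks are the SCCs. So the two incremental problems are equivalent up to polylogarithmic factors. The reduction also gives a deterministic static algorithm that runs in $O(m\,\mathrm{polylog}\,n)$ time for every fixed $k$ (Corollary~\ref{cor:static}), and an almost-linear incremental algorithm for $k$-vertex-connectivity queries (Corollary~\ref{cor:vertex}). We do not obtain constant-time separating cuts for $k\ge3$, and our dependence on $k$ is exponential.

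\paragraph{Related Work.}
The blocks of a static digraph can be found in linear time for $k\le3$ \cite{Tarjan72,GILP15,GIK24}. Georgiadis et al.~\cite{GKKPP26} recently gave randomized algorithms that take $O(m\sqrt n\log n)$ time for $k=4$, and for any fixed $k$ if the input is $(k-2)$-edge-connected. For general sparse digraphs and fixed $k>4$, the best bound has been the $O(mn)$ of Nagamochi and Watanabe \cite{NW93}, and improving it is left open in \cite{GKKPP26}.

In the incremental setting, $2$-vertex-connectivity can be maintained in $O(mn)$ total time \cite{GIP18}. The same paper proves a conditional lower bound for queries that name a failed edge along with the two vertices. That bound does not apply to witnesses, which the algorithm is free to choose. Saranurak, Xie, and Zhou \cite{SXZ26} maintain one global minimum cut of size less than $k$ in $O(km\log n)$ total time; this does not determine the blocks. The rooted flow-augmentation of Anand, Saranurak, and Wang \cite{ASW26} shares our aim of treating all small rooted cuts through a few modified graphs. It is static and randomized, and takes polynomial time.

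\paragraph{Our Techniques.}
Two vertices fail to be $k$-edge-connected when a set $X$ with fewer than $k$ entering edges contains exactly one of them. Reversing a path that starts outside $X$ and ends inside it lowers the number of entering edges by one. When none is left, $X$ is a union of SCCs. The difficulty is to do this for all sets $X$ with few graphs, and in such a way that these graphs undergo only insertions.

We divide the vertices of a search tree into $O(\log^2 n)$ ranks, so that the vertices of each rank are reached from smaller ranks by edge-disjoint paths. Reversing all the paths of one rank makes progress on every set whose smallest rank it is. It may also make a large cut look small, so we put a \emph{label} at the end of each path and charge a set for the labels it contains. After the reversal, some vertices are no longer reachable from the root. They cannot be ranked, although later insertions may make them reachable. We leave them out of the next graph and record only the labels upstream of them. A small family of guesses ensures that $X$ is never charged for a label it did not already contain.

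Several ingredients have earlier sources. Cen et al.~\cite{CLNPQS21} send flow to the centroids of an arborescence in order to find a minimum cut that the arborescence crosses once. Path reversal underlies the local cut algorithm of Chechik et al.~\cite{CHILP17}, and the description of minimum cuts by residual graphs is due to Picard and Queyranne \cite{PQ80}. Our ranks combine centroids with the logarithmic method of Bentley and Saxe \cite{BS80}. The guessing is an instance of random separation \cite{CCC06}, derandomized with \cite{NSS95}. The treatment of merging SCCs follows \cite{GIP16}, and minimal sets with one entering edge are used for $2$-edge-connectivity in \cite{GGI25}, building on \cite{Gabow16,GIK24}.

\section{Cuts, ranks, and strongly connected components}
\label{sec:prelim}

The input graph has a known set $V$ of $n\ge2$ vertices and starts with no edges. Parallel edges are allowed, and we assume $m\ge n$. The \emph{size} of a graph is its number of vertices plus edges. We write $G[C]$ for the subgraph induced by $C$, and $G^R$ for $G$ with all edges reversed.

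The graphs in our recursion grow in \emph{steps}, and one step may insert any number of vertices and edges. All statements about a changing object refer to its state at the end of a step. Since we only insert, blocks can merge but never split.

\subsection{Cuts and path reversals}

Let $\rho_H(X)$ be the number of edges of a digraph $H$ that enter the vertex set $X$. We say that $X$ \emph{separates} two vertices if it contains exactly one of them. By Menger's theorem, $u$ and $v$ are $k$-edge-connected in $H$ if and only if no set $X$ with $\rho_H(X)<k$ separates them.

\begin{lemma}
\label{lem:root}
Let $C$ be an SCC of $G$ and let $s\in C$. Vertices $u,v\in C$ are $k$-edge-connected if and only if they are not separated by any $X\subseteq C\setminus\{s\}$ with $\rho_{G[C]}(X)<k$ or $\rho_{G^R[C]}(X)<k$.
\end{lemma}
\begin{proof}
Paths between vertices of $C$ stay in $C$. Apply Menger's theorem to $G[C]$, and replace a set that contains $s$ by its complement.
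\end{proof}

\begin{lemma}
\label{lem:reverse}
Reversing a path from $x$ to $c$ changes $\rho_H(X)$ by $[x\in X]-[c\in X]$, where $[\cdot]$ is $1$ if the condition holds and $0$ otherwise.
\end{lemma}
\begin{proof}
The number of path edges that leave $X$ minus the number that enter it is $[x\in X]-[c\in X]$.
\end{proof}

\subsection{Ranks in a growing tree}
\label{sec:ranks}

Let $T$ be a tree with root $s$ that grows by the addition of at most $n$ leaves. List its $w$ non-root vertices in order of arrival. Cut the list into consecutive \emph{chunks} whose sizes are the powers of two in the binary expansion of $w$, largest first. A new leaf is merged with a possibly empty suffix of the chunks into one new chunk, and the merged chunks cease to exist.

For each chunk $I$ we compute a centroid decomposition of the forest $T[I]$. (A centroid of a tree is a vertex whose removal leaves parts of at most half the size.) For $\delta=0,1,\dots$, we remove one centroid from each remaining tree and give it \emph{depth} $\delta$. Thus $\delta\le\log_2|I|$. The \emph{rank} of a vertex is the pair $(I,\delta)$ of its chunk and depth. Ranks are ordered first by chunk, earlier chunks being smaller, and then by depth. The root is below all ranks.

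For $c\ne s$, the \emph{piece} $Q(c)$ is the connected component of $c$ in the subforest of $T$ induced by the vertices whose rank is at least that of $c$. Let $P(c)$ be the tree path that starts at the parent of the topmost vertex of $Q(c)$ and ends at $c$.

\begin{lemma}
\label{lem:ranks}
Ranks have the following properties.
\begin{itemize}
\item[(a)] Distinct vertices $c$ of equal rank have disjoint pieces and edge-disjoint paths $P(c)$. The first vertex of $P(c)$ has smaller rank than $c$, and the others are in the chunk of $c$.
\item[(b)] If $X\not\ni s$ induces a subtree of $T$ and $c$ is a vertex of minimum rank in $X$, then $X\subseteq Q(c)$.
\item[(c)] While the chunk of $c$ exists, $P(c)$ does not change, and $Q(c)$ changes only by gaining new leaves of $T$.
\item[(d)] For each vertex $y$, there are $O(\log^2 n)$ ranks $(I,\delta)$, over the whole process, such that at some moment $y$ is in $I$ or in a later chunk.
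\end{itemize}
The ranks and the paths can be maintained in $O(\log^2 n)$ amortized time per leaf.
\end{lemma}
\begin{proof}
Ancestors arrive before their descendants. So the tree path between two vertices of a chunk $I$ avoids all later chunks. If two vertices of rank $(I,\delta)$ were in the same piece, this path would lie in $I$ and avoid the vertices of depth less than $\delta$. They would then be chosen from the same tree in round $\delta$, which is impossible. Every vertex of $P(c)$ but the first is an ancestor of $c$ in $Q(c)$, and hence lies in $I$. This proves (a), and (b) holds by definition. For (c), while $I$ exists, the earlier chunks do not change and all later vertices have larger ranks than those of $I$.

For (d), there are $O(\log n)$ chunks when $y$ arrives. A chunk created afterwards either comes after $y$ or contains $y$, and the chunks that contain $y$ have sizes that at least double. Each chunk has $O(\log n)$ depths. Finally, a chunk $I$ is decomposed in $O(|I|\log n)$ time, which gives the time bound.
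\end{proof}

\subsection{Universal families}

\begin{lemma}[Naor, Schulman, and Srinivasan \cite{NSS95}]
\label{lem:universal}
Given a set $U$ with $|U|\ge2$ and an integer $t$, one can deterministically construct, in $2^{O(t)}|U|\log|U|$ time, a family $\cF$ of $2^{O(t)}\log|U|$ subsets of $U$ with the following property. For all disjoint $A,B\subseteq U$ with $|A|+|B|\le t$, some $F\in\cF$ contains $A$ and is disjoint from $B$.
\end{lemma}

\subsection{Incremental SCCs and names}

\begin{theorem}[Chen et al.~\cite{CKLMP24}]
\label{thm:scc}
There is a deterministic algorithm that explicitly maintains the SCCs of a digraph of final size $N$ under edge insertions, in total time $N\cdot e^{O(\log^{167/168}N\log\log N)}=N^{1+o(1)}$.
\end{theorem}

To allow vertex insertions and an unknown $N$, we reserve isolated vertices and restart the algorithm whenever the size doubles.

To \emph{maintain} a partition whose classes only merge means to store with every vertex the \emph{name} of its class, which is one of its members, and to report all changes of names. When two classes are united we rename the smaller one, so each vertex is renamed at most $\log_2 n$ times. We use this convention for both SCCs and blocks.

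\begin{lemma}
\label{lem:keys}
Suppose each vertex has a changing key of at most $\ell$ words. Suppose also that, after every step, equality of keys defines a partition whose classes only merge. This partition can be maintained in $O(\ell\log n)$ amortized time per key assignment.
\end{lemma}
\begin{proof}
Keep a balanced search tree that maps each key to the list of its vertices. At the end of a step, remove the vertices with changed keys from their lists. The vertices left in a list were already in one class. Now append each changed or new vertex to the list of its key, and unite its class with that of the first vertex of the list.
\end{proof}

\section{Incremental $k$-edge-connectivity in strongly connected digraphs}
\label{sec:strong}

We construct an algorithm $\mathsf{IncECB}_k$ for general digraphs by induction on $k$, where $\mathsf{IncECB}_1$ is the algorithm of Theorem~\ref{thm:scc}. Let $k\ge2$, and assume that $\mathsf{IncECB}_j$ is available for every $j<k$. This section deals with a growing digraph that is strongly connected after each step. Section~\ref{sec:general} completes the induction.

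\subsection{Instances and tags}

An \emph{instance} consists of a digraph $H$ with a root $s$, a set $L(y)$ of \emph{labels} for every vertex $y$, and a \emph{budget} $r\in\{0,\dots,k-1\}$. The root has no labels, and all other vertices belong to $V$. Labels are taken from $\{r+1,\dots,k\}\times V$. A step may add vertices and edges, and may add labels to the sets $L(y)$. The size of an instance is the size of $H$ plus $\sum_y|L(y)|$.

For a nonempty vertex set $X$ that avoids the root, let
\[
L(X)=\bigcup_{y\in X}L(y),\qquad \cost_H(X)=\rho_H(X)+|L(X)|.
\]
We call $X$ \emph{small} if $\cost_H(X)<k$. Every instance will satisfy the following invariant:
\begin{equation}
\label{eq:positive}
\cost_H(X)\ge1\quad\text{for every nonempty $X$ that avoids the root.}
\end{equation}
A strongly connected digraph with no labels satisfies \eqref{eq:positive}, and its small sets are the ones that appear in Lemma~\ref{lem:root}.

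Let $\pred(x)$ be the set of vertices that reach $x$ in $H$, including $x$. No edge enters this set. We keep a growing set $\Lambda(x)\subseteq L(\pred(x))$ as follows. Each vertex accepts the first $k$ distinct labels that it either carries or is offered, and it offers every accepted label along all its outgoing edges. A label of $L(\pred(x))$ can fail to arrive at $x$ only if some vertex of $\pred(x)$ has accepted $k$ labels, and then so has $x$. Hence
\begin{equation}
\label{eq:lambda}
|\Lambda(x)|<k\quad\text{implies}\quad\Lambda(x)=L(\pred(x)).
\end{equation}

A vertex $v$ is \emph{tagged} in $H$ if it is not reachable from $s$ and $|\Lambda(v)|<k$. In this case $\pred(v)$ is a small set of cost $|\Lambda(v)|$. Put
\[
j(v)=\min\{k-|\Lambda(v)|,\;r+1\}.
\]
By \eqref{eq:positive} we have $1\le j(v)\le k-1$. The \emph{tag} of $v$ consists of $j(v)$ and the name of the $j(v)$-edge-connected block of $v$ in $H-s$. Every other vertex of $V$, whether it belongs to $H$ or not, has the empty tag.

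Vertices in the same SCC have the same set $\pred$. Therefore, if $v$ is tagged, the vertices that share its tag are exactly those of its $j(v)$-edge-connected block in $H-s$.

\begin{lemma}
\label{lem:tag-sound}
If $u$ and $v$ have different tags in $H$, then a small set of $H$ separates them.
\end{lemma}
\begin{proof}
We may assume that $v$ is tagged. If $u\notin\pred(v)$, take $\pred(v)$. If $u\in\pred(v)$ and $v\notin\pred(u)$, take $\pred(u)$, which is small because it is contained in $\pred(v)$ and has no entering edge.

Otherwise $u$ and $v$ lie in one SCC $C\subseteq\pred(v)$, and they are not $j(v)$-edge-connected. So they are separated by a set $Y\subseteq C$ with $\rho_{H[C]}(Y)<j(v)$. Let $X=Y\cup(\pred(v)\setminus C)$. No edge goes from $C$ to $\pred(v)\setminus C$, since its head would belong to $C$. Hence $\rho_H(X)=\rho_{H[C]}(Y)$, and $\cost_H(X)<j(v)+|\Lambda(v)|\le k$.
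\end{proof}

\subsection{Child instances}

Tags deal with the vertices that the root cannot reach. The other vertices are passed to instances with a smaller budget. Let $\cF$ be the family of Lemma~\ref{lem:universal} for $U=\{1,\dots,k\}\times V$ and $t=2k$. It is computed once and shared by all instances, including those used for smaller values of $k$.

Fix an instance $H$ and a set $F\in\cF$. Let $H_F$ be $H$ with an additional edge $(s,y)$ for each vertex $y$ that carries a label from $F$. A vertex is \emph{wet} if it is reachable from $s$ in $H_F$, and \emph{dry} otherwise. Wet vertices stay wet. If $x$ is dry, then so is all of $\pred(x)$. An incremental search from $s$ grows a tree $T_F$ of $H_F$ that spans the wet vertices, with edges directed away from $s$. We rank its vertices as in Section~\ref{sec:ranks}.

If $r\ge1$, then $H$ has a \emph{child} $H'$ with budget $r-1$ for each $F\in\cF$ and each current rank $(I,\delta)$ of $T_F$. The vertices of rank $(I,\delta)$ are the \emph{anchors} of this child. The child exists as long as the chunk $I$ does, and is defined as follows.
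\begin{itemize}
\item \emph{Vertices.} These are a new root $s'$ and the set $W$ of wet vertices that lie in $I$ or in a later chunk.
\item \emph{Edges.} For every edge $(x,y)$ of $H_F$ with $y\in W$ and $x$ wet, take the edge $(x,y)$ if $x\in W$, and the edge $(s',y)$ otherwise. Then reverse the path $P(c)$ of every anchor $c$. The first vertex of $P(c)$ is read as $s'$ if it is not in $W$.
\item \emph{Labels.} The label set $L'(y)$ of $y\in W$ contains $L(y)$. An anchor $c$ also gets the label $(r,c)$, which does not occur in $H$. Finally, at the end of every step and for every edge $(x,y)$ with $x$ dry and $y\in W$, we add $\Lambda(x)$ to $L'(y)$. Labels are never removed, even if $x$ later becomes wet.
\end{itemize}
By Lemma~\ref{lem:ranks}(a) and (c), the reversed paths are edge-disjoint and are fixed when the child is created. A wet vertex never enters or leaves $W$ after the step in which it became wet or the child was created. Hence the child undergoes only insertions.

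The next two lemmata show that children introduce no false separations and lose no true ones.

\begin{lemma}
\label{lem:child-sound}
Every child $H'$ of $H$ satisfies \eqref{eq:positive}. If a small set of $H'$ separates two vertices of $V$, then so does a small set of $H$.
\end{lemma}
\begin{proof}
Let $Y$ be a small set of $H'$, and let $t$ be the number of anchors in $Y$. Let $D$ be the union of the sets $\pred(x)$ over all dry vertices $x$ that have an edge into $Y$, and put $Y^*=Y\cup D$. For each such $x$ we have $\Lambda(x)\subseteq L'(Y)$, so $|\Lambda(x)|<k$. By \eqref{eq:lambda}, $L(Y^*)\subseteq L'(Y)$. The $t$ labels created for the anchors in $Y$ are in $L'(Y)$ but not in $L(Y^*)$. Thus
\[
|L(Y^*)|\le|L'(Y)|-t .
\]
No edge enters $D$, so every edge of $H$ that enters $Y^*$ goes from a wet vertex into $Y$. All these edges enter $Y$ in the child before the reversals. By Lemma~\ref{lem:reverse}, the reversals lower the number of edges entering $Y$ by at most $t$. Thus
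\[
\rho_H(Y^*)\le\rho_{H'}(Y)+t .
\]
Adding the two bounds gives $\cost_H(Y^*)\le\cost_{H'}(Y)$. In particular $\cost_{H'}(Y)\ge1$, which proves \eqref{eq:positive}.

Now let $v\in Y$ and $u\notin Y$. If $u\notin D$, then $Y^*$ separates $u$ and $v$. If $u\in D$, then $\pred(u)\subseteq D$ has cost at most $|L(Y^*)|<k$. It contains $u$, and it does not contain the wet vertex $v$.
\end{proof}

\begin{lemma}
\label{lem:child-complete}
Let $X$ be a small set of $H$ with $\rho_H(X)\le r$, and let $v\in X$. Then at least one of the following holds:
\begin{itemize}
\item[(i)] $v$ is tagged in $H$, and $\rho_H(X)<j(v)$.
\item[(ii)] $r\ge1$, and some child $H'$ has a small set $X'$ with $v\in X'\subseteq X$ and $\rho_{H'}(X')\le r-1$.
\end{itemize}
\end{lemma}
\begin{proof}
Throughout the proof, $L(X)$ is the current label set of $X$, and $Z$ is the set of tails of the edges that currently enter $X$. Both have fewer than $k$ elements. Consider $z\in Z$. If $L(\pred(z))\not\subseteq L(X)$ held at the end of some step so far, take the first such step and choose a label $\ell_z$ that was then in $L(\pred(z))\setminus L(X)$. These choices depend only on $X$ and on the history of $H$. By Lemma~\ref{lem:universal}, some $F\in\cF$ contains all the chosen labels and is disjoint from $L(X)$. Wet and dry now refer to this $F$.

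We claim that, at the end of every step so far,
\begin{equation}
\label{eq:dry}
L(\pred(x))\subseteq L(X)\quad\text{for every dry vertex } x\in X\cup Z .
\end{equation}
If $z\in Z$ violates the inclusion at some step, then a vertex of $\pred(z)$ carries $\ell_z$ at that step, so $z$ is wet. Next let $x\in X$ be dry. Every vertex of $\pred(x)$ is in $X$, or in $\pred(z)$ for some $z\in Z\cap\pred(x)$. Such a vertex $z$ is dry, so the claim follows.

Suppose $v$ is dry. Then it is not reachable from $s$ in $H$, and \eqref{eq:dry} gives $|\Lambda(v)|\le|L(X)|<k$. So $v$ is tagged. Moreover, $\rho_H(X)<k-|L(X)|\le k-|\Lambda(v)|$ and $\rho_H(X)<r+1$. This is (i).

Suppose $v$ is wet. No vertex of $X$ carries a label from $F$, so the same edges enter $X$ in $H_F$ and in $H$. There is at least one such edge, and hence $r\ge1$. Let $X'$ be the set of wet vertices of $X$, let $(I,\delta)$ be the smallest rank in $X'$, and let $H'$ be the child for $F$ and $(I,\delta)$. Then $v\in X'\subseteq W$, and $X'$ contains $t\ge1$ anchors.

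Before the reversals, every edge that enters $X'$ in the child comes from a different edge that enters $X$ in $H$. Each reversed path starts at a vertex of rank smaller than $(I,\delta)$, and therefore outside $X'$. By Lemma~\ref{lem:reverse},
\[
\rho_{H'}(X')\le\rho_H(X)-t\le r-1 .
\]
Every edge with its head in $X'$ has its tail in $X\cup Z$. By \eqref{eq:dry}, all the labels that dry vertices have ever passed to $X'$ belong to $L(X)$. Hence $|L'(X')|\le|L(X)|+t$. It follows that $\cost_{H'}(X')\le\cost_H(X)<k$, which is (ii).
\end{proof}

\subsection{The Algorithm}

Let $G[C]$ be a growing strongly connected digraph, and fix a vertex $s\in C$. We create two \emph{top instances}, $G[C]$ and $G^R[C]$, each with root $s$, no labels, and budget $k-1$. After every step we call \textsf{Update} on both.

\begin{algorithm}[h]
\DontPrintSemicolon
Update the sets $\Lambda(x)$ and the set of vertices reachable from the root $s$.\;
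\ForEach{$j=1,\dots,\min\{k-1,r+1\}$}{
  Pass the new vertices and edges of $H-s$ to this instance's copy of $\mathsf{IncECB}_j$.\;
}
Update the tags that have changed.\;
\If{$r\ge1$}{
  \ForEach{$F\in\cF$}{
    Extend $T_F$ to all wet vertices, and update the ranks.\;
    Discard the children whose chunks no longer exist, with their descendants.\;
    Create a child for each rank of each new chunk.\;
    \ForEach{child $H'$ for $F$ that gains vertices, edges, or labels}{
      Insert them into $H'$ as one step, and call \textsf{Update}$(H')$.\;
    }
  }
}
\caption{\textsf{Update}$(H)$, for an instance $H$ with budget $r$}
\end{algorithm}

The \emph{signature} of a vertex $v\in C$ is the sorted list of the pairs (identifier of $H$, tag of $v$ in $H$). Here $H$ ranges over those top instances and their current descendants in which $v$ is tagged. We change the signature whenever a tag changes or an instance is discarded.

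\begin{lemma}
\label{lem:correct}
Two vertices of $C$ are $k$-edge-connected if and only if their signatures are equal.
\end{lemma}
\begin{proof}
Suppose $u$ and $v$ have different tags in some instance. By Lemma~\ref{lem:tag-sound}, a small set of that instance separates them. By repeated use of Lemma~\ref{lem:child-sound}, so does a small set of a top instance. By Lemma~\ref{lem:root}, they are not $k$-edge-connected.

Conversely, suppose they are not $k$-edge-connected. By Lemma~\ref{lem:root}, a top instance has a set $X$ of cost at most $k-1$ that contains one of them, say $v$, and not $u$. Apply Lemma~\ref{lem:child-complete}. In case (ii) we pass to a child and a subset of $X$ that contains $v$, and repeat. The budget drops each time, so we arrive at case (i) in some instance $H$. There, $v$ is tagged and lies in a set that avoids $u$ and has fewer than $j(v)$ entering edges. So $u$ is not in the $j(v)$-edge-connected block of $v$ in $H-s$, and their tags differ.
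\end{proof}

\subsection{Running time}

Let $\Gamma=(2^k\log_2 n)^{c}$, where $c$ is a sufficiently large absolute constant.

\begin{lemma}
\label{lem:one-instance}
Let $H$ be an instance of final size $N$.
\begin{itemize}
\item[(a)] The final sizes of all the children that $H$ ever has add up to at most $\Gamma N$. Every vertex belongs to at most $\Gamma$ of these children.
\item[(b)] The calls \textsf{Update}$(H)$ take at most $\Gamma N$ time in total, excluding the calls to $\mathsf{IncECB}_j$, the recursive calls, and the changes to signatures. The tags in $H$ change at most $\Gamma N$ times.
\end{itemize}
\end{lemma}
\begin{proof}
We have $|\cF|=2^{O(k)}\log n$. By Lemma~\ref{lem:ranks}(d), for each $F$, a vertex $y$ belongs to $O(\log^2n)$ children over the whole sequence. In each of them it accounts for one vertex and $|L(y)|+1$ labels. In addition, each edge of $H_F$ into $y$ accounts for at most one edge and $k$ labels. Every child has a non-root vertex, which pays for its root. This proves (a).

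Maintaining $\Lambda$ takes $O(k)$ offers per edge, and each search scans every edge $O(1)$ times. Each vertex keeps a list of the children that contain it. For a given child, an edge $(x,y)$ is examined when it is inserted, when $y$ joins the child, when $x$ becomes wet, and when $\Lambda(x)$ grows. This happens $O(k)$ times. We store all sets in balanced search trees, so the cost of an instance depends on $n$ only through logarithmic factors. Discarding an instance is charged to its creation. Finally, the tag of $v$ changes only when $v$ is inserted or becomes reachable, when $\Lambda(v)$ grows, or when $v$ is renamed in one of fewer than $k$ partitions. This happens $O(k\log n)$ times.
\end{proof}

\begin{theorem}
\label{thm:strong}
The signatures and the $k$-edge-connected blocks of a growing strongly connected digraph of final size $N$ can be maintained in $O(\Gamma^{2k+1}N\log n)$ time, plus the following calls. For each $d=0,\dots,k-1$, the algorithms $\mathsf{IncECB}_j$ with $j\le\min\{k-1,k-d\}$ are run on graphs of total size $O(\Gamma^dN)$.
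\end{theorem}
\begin{proof}
The instances $d$ levels below a top instance have budget $k-1-d$. By Lemma~\ref{lem:one-instance}(a), their total size is $O(\Gamma^dN)$, and a signature has $O(\Gamma^k)$ entries. By Lemma~\ref{lem:one-instance}(b), the instances take $O(\Gamma^{k+1}N)$ time and cause $O(\Gamma^{k+1}N)$ changes to signatures. By Lemma~\ref{lem:correct}, we can apply Lemma~\ref{lem:keys} with the signatures as keys, at a cost of $O(\Gamma^k\log n)$ per change.
\end{proof}

\section{Incremental algorithm for $k$-edge-connected blocks in general graphs}
\label{sec:general}

We now define $\mathsf{IncECB}_k$ for a digraph $G$ that need not be strongly connected. We maintain the SCCs of $G$ by Theorem~\ref{thm:scc}, and keep a root and two top instances for each SCC. A new vertex starts as an SCC of its own. Every new edge is stored in the adjacency lists of $G$, and is also passed to the top instances of an SCC if it has both ends in that SCC.

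Suppose a step merges several SCCs into $C$. Let $C_1$ be one of them with the most vertices. We keep the root and the instances of $C_1$, and discard those of the others. We then scan the edges incident to $C\setminus C_1$, and add the missing vertices and edges of $G[C]$ to the instances of $C_1$, all in one step.

The key of a vertex consists of the root of its SCC and its signature. By Lemma~\ref{lem:correct}, two vertices have equal keys exactly when they are $k$-edge-connected in $G$. So Lemma~\ref{lem:keys} maintains the blocks, and the induction on $k$ is complete.

\begin{lemma}
\label{lem:merge}
If $G$ has final size $N$, then the scans take $O(N\log n)$ time, and the top instances ever created have total size $O(N\log n)$.
\end{lemma}
\begin{proof}
Whenever a vertex lies in $C\setminus C_1$, the number of vertices in its SCC at least doubles. This happens at most $\log_2n$ times. Apart from its original insertion, a vertex or edge is scanned or added to an instance only when this happens to the vertex or to an end of the edge.
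\end{proof}

\begin{theorem}
\label{thm:main}
The $k$-edge-connected blocks of a digraph with $n$ vertices can be maintained deterministically through $m\ge n$ edge insertions in $m\,(2^k\log n)^{O(k)}$ time, plus the time needed to maintain the SCCs of incremental digraphs of total size $m\,(2^k\log n)^{O(k)}$. In particular, the total time is $m^{1+o(1)}$ for every fixed $k$, and for $k=o(\sqrt{\log n})$.
\end{theorem}
\begin{proof}
Charge each run of the SCC algorithm only the final size of its graph. Under this accounting, let $f(i)$ be the least number such that $\mathsf{IncECB}_i$ takes at most $f(i)N$ time on every graph of final size $N$ whose vertices belong to $V$. We use the same $\Gamma$ for all $i\le k$, and show that $f(i)\le\Gamma^{4i}$.

We have $f(1)\le\Gamma$. For $i\ge2$, Theorem~\ref{thm:strong} and Lemma~\ref{lem:merge} give
\[
f(i)\;\le\;O(\Gamma^{2i+1}\log^2n)+O(\log n)\sum_{d=0}^{i-1}\Gamma^d\sum_{j\le\min\{i-1,\,i-d\}}f(j).
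\]
The first term is at most $\Gamma^{2i+2}\le\Gamma^{4i-2}$. By induction, each product $\Gamma^df(j)$ is at most $\Gamma^{4i-3}$, so the second term is at most $O(k^2\log n)\,\Gamma^{4i-3}\le\Gamma^{4i-2}$. Hence $f(i)\le\Gamma^{4i}$.

The family $\cF$ is built in at most $\Gamma n$ time, and the first claim follows. If $k=o(\sqrt{\log n})$, then $\Gamma^{4k}=n^{o(1)}$, and Theorem~\ref{thm:scc} gives the second claim.
\end{proof}

\begin{corollary}
\label{cor:static}
The $k$-edge-connected blocks of a static digraph can be computed deterministically in $m\,(2^k\log n)^{O(k)}$ time.
\end{corollary}
\begin{proof}
Insert the whole graph in one step. Then every graph in the recursion receives just one step, and its SCCs can be found in linear time \cite{Tarjan72}.
\end{proof}

\section{Connectivity queries}
\label{sec:queries}

We store the names of the blocks of the input graph in an array. Two vertices are $k$-edge-connected if and only if their names agree, which is a constant-time test. A bucket sort of the vertices by name lists all the blocks in $O(n)$ time. It remains to provide witnesses for $k=2$, and to treat vertex connectivity.

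\subsection{Witnesses for $2$-edge-connectivity}

If two vertices are in different SCCs, we report that fact; no edge is needed to separate them. So fix an SCC $C$ with root $s$, maintained as in Section~\ref{sec:general}. We describe a structure for $G[C]$, and keep a second one for $G^R[C]$. Let $T$ be a spanning tree of $G[C]$ directed away from $s$. When $C$ grows, a search attaches the new vertices to $T$ as leaves. We rank $T$ as in Section~\ref{sec:ranks}.

A \emph{$1$-in set} is a nonempty set $X\subseteq C\setminus\{s\}$ that exactly one edge of $G[C]$ enters. If it separates two vertices of $C$, then this edge is a witness for them. Every component of $T[X]$ has an entering tree edge, so $X$ induces a subtree of $T$. If two $1$-in sets $X$ and $Y$ intersect, then
\[
\rho(X\cap Y)\le\rho(X)+\rho(Y)-\rho(X\cup Y)\le1,
\]
so $X\cap Y$ is a $1$-in set. Hence a vertex $v$ that lies in some $1$-in set lies in a unique minimal one, $M(v)$.

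For each $c\in C\setminus\{s\}$ we maintain a graph $R(c)$ on $Q(c)\cup\{\sigma\}$, where $\sigma$ stands for all the vertices outside $Q(c)$. We take the edges of $G[C]$ whose heads are in $Q(c)$, reverse the path $P(c)$, and add an edge $(x,\sigma)$ for every $x\in Q(c)$. By Lemma~\ref{lem:ranks}(c), $R(c)$ undergoes only insertions until the chunk of $c$ ceases to exist, and it is then discarded. Write $P(c)$ as $p_0=\sigma,p_1,\dots,p_h=c$, and let $e_i$ be the tree edge that enters $p_i$.

Call a nonempty set $X\subseteq Q(c)$ \emph{closed} if no edge of $R(c)$ enters it. The vertex $c$ reaches all of $R(c)$, by the reversed path and the other tree edges. So every closed set contains $c$. By Lemma~\ref{lem:reverse}, the closed sets are exactly the $1$-in sets $X$ with $c\in X\subseteq Q(c)$. A closed set meets $P(c)$ in a suffix $p_i,\dots,p_h$ with $i\ge1$, and its entering edge in $G[C]$ is $e_i$.

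Say that $c$ is \emph{active} for $v$ if $v\in Q(c)$ and $v$ is not in the SCC of $\sigma$ in $R(c)$. Equivalently, $v$ lies in a closed set of $R(c)$. Let $\home(v)$ be the vertex of largest rank that is active for $v$, if there is one.

\begin{lemma}
\label{lem:home}
If a $1$-in set contains $v$ but not $u$, then $\home(v)$ exists, and $u$ and $v$ are in different SCCs of $R(\home(v))$.
\end{lemma}
\begin{proof}
Let $c$ have minimum rank in $M(v)$. By Lemma~\ref{lem:ranks}(b), $M(v)\subseteq Q(c)$. So $M(v)$ is closed in $R(c)$, and $c$ is active for $v$. If $c'$ is also active for $v$, then $Q(c')$ contains a $1$-in set that contains $v$. It therefore contains $M(v)$, and in particular $c$. By Lemma~\ref{lem:ranks}(a), either $c'=c$ or $c'$ has smaller rank. Thus $c=\home(v)$. Since $u\notin M(v)$, the vertex $u$ does not reach $v$ in $R(c)$.
\end{proof}

We now work in a single graph $R=R(c)$. For a vertex $x$ of $R$, let
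\[
a(x)=\min\{i: p_i\text{ reaches }x\},\qquad b(x)=\max\{i: x\text{ reaches }p_i\}.
\]
Both exist. Since the path is reversed, $p_i$ reaches $x$ exactly when $i\ge a(x)$, and $x$ reaches $p_i$ exactly when $i\le b(x)$. Call $x$ \emph{bound} if $a(x)\le b(x)$, and \emph{free} otherwise. A vertex is bound exactly when its SCC meets the path, and then $a(x)$ and $b(x)$ are the extreme indices in that SCC. We store these indices with the SCC.

An index $i\in\{1,\dots,h\}$ is \emph{live} if $p_{i-1}$ does not reach $p_i$. Every nonzero value $a(x)$ is live.

\begin{lemma}
\label{lem:separate}
Let $x$ and $y$ be in different SCCs of $R$. In both cases below, $e_i$ enters a $1$-in set that separates $x$ and $y$.
\begin{itemize}
\item[(i)] Both vertices are bound, and $i=\max\{a(x),a(y)\}$.
\item[(ii)] The vertex $x$ is free, and $i$ is any live index with $b(x)<i\le a(x)$.
\end{itemize}
\end{lemma}
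\begin{proof}
For a live index $i$ and a vertex $z$ with $a(z)\ge i$, let $X(i,z)$ be the set of vertices that reach $p_i$ or $z$. It contains $p_i$ but not $p_{i-1}$. It does not contain $\sigma$ either, because $p_{i-1}$ reaches $\sigma$. So it is closed, and its entering edge is $e_i$.

In case (i), suppose $i=a(y)$. The index ranges of the two SCCs are disjoint intervals, so $b(x)<i$. Then $X(i,p_i)$ contains $y$ and not $x$.

In case (ii), $x$ belongs to $X(i,x)$ but not to $X(i,p_i)$. If neither set separates $x$ and $y$, then $y$ reaches $x$. It follows that $a(y)\ge a(x)\ge i$ and that $x$ does not reach $y$. So $X(i,y)$ contains $y$ and not $x$.
\end{proof}

Case (ii) does not require the exact values of $a(x)$ and $b(x)$, which may change many times. It is enough to know a point between them. We find one by a lazy binary search, which resembles the use of reachability from selected vertices in \cite{BC18}.

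\begin{lemma}
\label{lem:position}
Let $N$ be the final size of $R$. Given its SCCs, we can maintain for every free vertex $x$ a number $\mu(x)$ with $b(x)<\mu(x)<a(x)$, in $O(N\log^2N)$ total time.
\end{lemma}
\begin{proof}
Split $[0,h]$ recursively. An interval $[l,l']$ with $l'-l\ge2$ has midpoint $\lfloor(l+l')/2\rfloor$, and is split into two halves that share this point. An interval $[l,l+1]$ has midpoint $l+\frac12$ and is not split. Each free vertex $x$ holds one of these intervals, $J(x)$, which is initially $[0,h]$. We let $\mu(x)$ be its midpoint.

We keep the invariant that $J(x)$ contains $b(x)$ and $a(x)$. Insertions preserve it, since they can only raise $b(x)$ and lower $a(x)$. If we learn that $b(x)\ge\mu(x)$ or that $a(x)\le\mu(x)$, then $J(x)$ has length at least two, and we replace it by its upper or lower half, respectively. So $J(x)$ changes $O(\log N)$ times.

Every edge $(x,y)$ satisfies $a(y)\le a(x)$ and $b(y)\le b(x)$. We call the edge \emph{violated} in the following three cases, each of which lets us halve an interval.
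\begin{itemize}
\item $x$ is free, $y$ is bound, and $\mu(x)\le b(y)$. Then $b(x)\ge\mu(x)$.
\item $x$ is bound, $y$ is free, and $a(x)\le\mu(y)$. Then $a(y)\le\mu(y)$.
\item Both are free and $\mu(x)<\mu(y)$. Two distinct intervals of the hierarchy cannot each have the midpoint of the other in its interior. So either $\max J(x)\le\mu(y)$, which gives $a(y)\le\mu(y)$, or $\min J(y)\ge\mu(x)$, which gives $b(x)\ge\mu(x)$.
\end{itemize}
After each step, we halve intervals until no edge is violated. Now let $x$ be free. On a path from $x$ to $p_{b(x)}$, let $z$ be the first bound vertex and $z'$ its predecessor. Then $\mu(x)\ge\mu(z')>b(z)\ge b(x)$. On a path from $p_{a(x)}$ to $x$, let $z$ be the last bound vertex and $z'$ its successor. Then $\mu(x)\le\mu(z')<a(z)\le a(x)$.

To find the violated edges, we check an edge when it is inserted, and whenever one of its ends becomes bound or changes its interval. An edge that passes the check and has exactly one bound end is stored with the SCC of that end. Each bound SCC has two mergeable heaps for this purpose, one for entering and one for leaving edges, keyed by $\mu$ of the free end. When SCCs merge, we merge their heaps and extract the edges that have become violated. An extracted edge is stored again only after one of its ends has changed. Hence each edge is handled $O(\log N)$ times, at a cost of $O(\log N)$ each.
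\end{proof}

\begin{theorem}
\label{thm:witness}
In $m^{1+o(1)}$ total time over $m\ge n$ insertions, we can deterministically maintain a structure with the following property. Given two vertices that are strongly connected but not $2$-edge-connected, it returns a witness in $O(1)$ worst-case time.
\end{theorem}
\begin{proof}
By Lemmata~\ref{lem:ranks}(d) and~\ref{lem:merge}, the graphs $R(c)$ ever built have total size $O(m\log^3n)$. For each of them we maintain the SCCs and the numbers of Lemma~\ref{lem:position}. Each vertex $v$ has a table with $O(\log^2n)$ entries, indexed by the logarithm of a chunk size and by a depth. An entry records the piece of that rank that contains $v$, if any, and points to the copy of $v$ in its graph. We recompute $\home(v)$ from this table when an entry changes or a copy of $v$ joins the SCC of $\sigma$. All this takes $O(m\,\mathrm{polylog}\,m)$ time, in addition to the SCC algorithm.

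Given $u$ and $v$, we inspect the at most four graphs $R(\home(u))$ and $R(\home(v))$ in the structures for $G[C]$ and $G^R[C]$. The tables locate both vertices in each graph in constant time. By Lemmata~\ref{lem:root} and~\ref{lem:home}, one of these graphs has them in different SCCs.

If both are bound there, Lemma~\ref{lem:separate}(i) gives a witness. Otherwise let $x$ be a free one, and let $i=a(p_{\lceil\mu(x)\rceil})$, which is stored with an SCC. We have $i\le\lceil\mu(x)\rceil\le a(x)$. The vertex $x$ does not reach $p_{\lceil\mu(x)\rceil}$, so it does not reach $p_i$, which is in the same SCC. Hence $i>b(x)\ge0$, and $i$ is live. By Lemma~\ref{lem:separate}(ii), $e_i$ is a witness. If it was found in $G^R[C]$, we return the corresponding edge of $G$.
\end{proof}

\subsection{Vertex connectivity}

Two distinct vertices are \emph{$k$-vertex-connected} if there are $k$ internally vertex-disjoint paths from each of them to the other. The following reduction uses an idea of Chuzhoy and Khanna \cite{CK09}.

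\begin{corollary}
\label{cor:vertex}
For every fixed $k$, there is a deterministic algorithm that processes $m\ge n$ edge insertions in $m^{1+o(1)}$ total time and tests in $O(\log n)$ time whether two vertices are $k$-vertex-connected.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:universal} with $U=V$ and $t=k+1$. For each set $F$ of the family, let $G_F$ be obtained from $G$ by splitting every $x\in F$ into an edge $(x^-,x^+)$. The edges that entered $x$ now enter $x^-$, and those that left $x$ now leave $x^+$. We maintain the $k$-edge-connected blocks of these $O(\log n)$ graphs.

If $u$ and $v$ are $k$-vertex-connected, then they are $k$-edge-connected in every $G_F$ with $u,v\notin F$. Suppose they are not. By Menger's theorem, all the paths in one direction can be destroyed by deleting fewer than $k$ elements, each an edge or a vertex other than $u$ and $v$. Some $F$ contains the deleted vertices and avoids $u$ and $v$. In that graph $G_F$, the two vertices are not $k$-edge-connected. So it suffices to compare their names in every $G_F$ with $u,v\notin F$.
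\end{proof}

\end{document}
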